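\documentclass[11pt, leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\R}{\mathbb R}
\newcommand{\St}{\mathcal S}
\newcommand{\Mi}{\mathcal M}
\newcommand{\Le}{\mathcal L}
\newcommand{\F}{\mathbf F}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Finiteness of embedded strictly stable minimal surfaces]
{Finiteness of embedded strictly stable minimal surfaces spanning a smooth Jordan curve}
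\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every smooth Jordan curve in $\R^3$ is shown to bound only finitely many embedded,
orientable, strictly stable minimal surfaces. Neither convexity of the curve nor a
bound on the genus is assumed. For this class of surfaces, the result settles a problem
of Yau (Problem section, \emph{Ann. of Math. Stud.} \textbf{102} (1982)). If the first
Jacobi eigenvalue is allowed to vanish, the surfaces form a finite set together with at
most finitely many analytic arcs, so only finitely many genera and areas occur. The
proof combines an analytic Lyapunov--Schmidt reduction with a new curvature estimate up
to the boundary.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

We prove that a smooth Jordan curve in $\R^3$ bounds only finitely many embedded,
orientable, strictly stable minimal surfaces, all topological types being counted
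together. This settles a finiteness problem of Yau \cite{Yau} for that class of surfaces.

\medskip

Throughout, $\Gamma\subset\R^3$ is an oriented regular Jordan curve of class $C^\infty$.

\begin{defn}
A \emph{minimal surface spanning $\Gamma$} is a minimal immersion $f:\Sigma\to\R^3$ of a
compact connected oriented surface, smooth up to the boundary, which restricts to an
orientation preserving diffeomorphism $\p\Sigma\to\Gamma$. Immersions that differ by a
reparametrization are identified. The surface is \emph{embedded} if $f$ is injective on
all of $\Sigma$; we then identify it with its image.
\end{defn}

Let $N$ be the unit normal and $A$ the second fundamental form. The Jacobi operator and
the second variation of area are
\[
 J=-\Delta_\Sigma-|A|^2,\qquad Q(u)=\int_\Sigma\big(|\nabla u|^2-|A|^2u^2\big).
\]
Let $\lambda_1$ be the first Dirichlet eigenvalue of $J$. The surface is \emph{stable}
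if $\lambda_1\geq0$, and \emph{strictly stable} if $\lambda_1>0$.

\medskip

Yau \cite[Problem 93]{Yau} asked for a proof that every smooth regular Jordan curve in
$\R^3$ bounds only finitely many stable minimal surfaces. Positive answers are known
when the surfaces minimize area or the curve is restricted. Tomi \cite{Tomi} treated
least-area disks spanning a real analytic curve. Hardt--Simon \cite{HSi} treated
surfaces of least area among all oriented surfaces spanning a smooth curve. Koiso
\cite{Koiso}, Anderson \cite{An} and Morgan \cite{Mo} obtained finiteness theorems for
stable surfaces under convexity hypotheses on the boundary. B\"ohme--Tromba \cite{BT}
proved that a generic curve bounds finitely many minimal disks.

For a general curve and surfaces that are merely stable, the obstacle is a loss of
compactness at the boundary. Half of Enneper's surface is embedded, stable, and bounded
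by a straight line; see White \cite{Wh}. Its rescalings show that no local curvature
estimate holds at the boundary, and they degenerate to a boundary branch point. Gao
\cite{Gao} has recently excluded boundary branch points for least-area disks (see also
Guo \cite{Guo}), by an area comparison that is not available under stability alone. An
announced finiteness theorem for relative minima spanning a real analytic curve has been
withdrawn \cite{Be}.

\medskip

Our first result needs neither area minimality nor any condition on the shape of
$\Gamma$.

\begin{thm}[Finiteness of strictly stable surfaces]\label{thm:finite}
The curve $\Gamma$ bounds only finitely many embedded, orientable, strictly stable
minimal surfaces. It also bounds only finitely many embedded orientable surfaces that
are strict local minimizers of area with respect to smooth perturbations fixing $\Gamma$.
\end{thm}

Theorem \ref{thm:finite} is a consequence of the following description of the set $\St$
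of all embedded stable minimal surfaces spanning $\Gamma$.

\begin{thm}[Structure of the set of embedded stable surfaces]\label{thm:main}
The following statements hold.
\begin{enumerate}
\item There is a constant $C(\Gamma)$ such that $\sup_\Sigma|A|\leq C(\Gamma)$ for all
$\Sigma\in\St$.
\item The set $\St$ is the disjoint union of a finite set and a finite, possibly empty,
collection of open real analytic arcs. Along each arc, $\lambda_1=0$ and the area and
genus are constant. In particular, only finitely many areas and genera occur in $\St$.
\item Each end of each arc converges smoothly to a stable minimal surface spanning
$\Gamma$ whose interior meets $\Gamma$. In particular, $\St$ is finite if $\Gamma$ has
total curvature at most $4\pi$.
\end{enumerate}
\end{thm}

We do not decide whether the arcs in (ii) can occur. Thus, if stability in Yau's problem
is read as $\lambda_1\geq0$, then the embedded orientable case is not fully settled here.
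It is reduced to the existence of such an arc.

\medskip
\noindent
{\bf Notation.} We write $|M|$ for the multiplicity one varifold of a surface $M$. For a
surface or varifold $V$, we let $\Theta(V,p,r)$ be its area in $B_r(p)$ divided by
$\pi r^2$, and $\Theta(V,p)=\lim_{r\to0}\Theta(V,p,r)$.

\subsection*{Mechanism of the proof}
At a stable surface the kernel of $J$ is trivial or spanned by a positive function. So a
Lyapunov--Schmidt reduction leaves at most one real analytic equation in one unknown. If
the surface is not isolated, this equation holds identically, and we obtain an arc of
minimal surfaces. The velocity of the arc is a positive Jacobi field. Hence
$\lambda_1=0$ along the arc and the enclosed volume increases strictly, so the arc
cannot close up. Once $\St$ is known to be precompact, this gives the theorems.

Most of the work goes into precompactness. If the curvature blows up, a theorem of
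P\'erez \cite{Pe} produces a small copy of half of Enneper's surface. Two of its sheets
make an angle that tends to zero at large scales. We show that such sheets never
separate again, however many scales intervene. The tool is a maximum principle for the
distance between sheets in a suitable conformal metric. An induction on the density then
shows that, near the blow-up point, $\Gamma$ lies in the interior of a smooth limit
surface. This property spreads along the whole curve, and it fails at the point of
$\Gamma$ farthest from the origin.

\medskip

The scheme in the first paragraph is taken from Le \cite{Le}, who used it to prove that
stable critical points of the Allen--Cahn functional are finite in number, drawing on
Jiang--Yu \cite{JY} and Hirsch--Smith \cite{HS}. For Plateau's problem, the argument with
an analytic arc and the enclosed volume goes back to Tomi \cite{Tomi}, and it also
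underlies \cite{An, HSi, Mo}. The propagation along $\Gamma$ is modeled on
Hardt--Simon \cite{HSi}. The second variation in Lemma \ref{lem:second} is a conformal
version of Frankel's argument \cite{Fr}; related computations appear in Brendle \cite{Br}
and Wylie \cite{Wy}. The new ingredients are Propositions \ref{prop:persist} and
\ref{prop:alt}, which yield Theorem \ref{thm:main}(i).

\medskip

Section \ref{sec:limits} studies limits of stable surfaces along the boundary. Section
\ref{sec:curv} contains the maximum principle and the curvature estimate. The analytic
reduction occupies Section \ref{sec:LS}, and the proofs of the main theorems are
completed in Section \ref{sec:finite}.

\section{Limits of stable surfaces along the boundary}\label{sec:limits}

This section collects the estimates we need and classifies two kinds of blow-up limits.
For the standard theory we refer to \cite{CM, Si}.

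\subsection{Known results}
Schoen \cite{Sc} proved that an orientable stable minimal surface $\Sigma$ immersed in
$\R^3$ satisfies
\begin{equation}\label{eq:schoen}
 |A|(x)\leq C_0/\dist_\Sigma(x,\p\Sigma),
\end{equation}
with $C_0$ universal. In particular, a complete one without boundary is a plane. We
shall also use the next two theorems.

\begin{thm}[P\'erez \cite{Pe}]\label{thm:perez}
A connected, properly embedded, orientable, stable minimal surface in $\R^3$ whose
boundary is a straight line, and whose area in $B_R(0)$ is $O(R^2)$, is a half-plane or
half of Enneper's surface.
\end{thm}

\begin{thm}[Allard \cite{Al}]\label{thm:allard}
Let $\sigma$ be a smooth embedded curve and $q\in\sigma$. Let $W$ be an integral
$2$-varifold that has no mass on $\sigma$ and is stationary in $\R^3\setminus\sigma$. If
$\Theta(W,q,r_i)\to1/2$ for some $r_i\to0$, then near $q$ the support of $W$ is an
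embedded $C^{1,\alpha}$ surface with boundary $\sigma$.
\end{thm}

Up to a similarity, Enneper's surface is parametrized by
\[
 z\longmapsto \mathrm{Re}\,\big(z-z^3/3,\ i(z+z^3/3),\ z^2\big),\qquad z\in\mathbb C,
\]
and its halves lie on the two sides of the line $\mathrm{Re}\,z=\mathrm{Im}\,z$. The
whole surface crosses itself. On either half, every nonzero linear function is unbounded
above and below, since it is the real part of a polynomial of degree $2$ or $3$.

\subsection{Admissible sequences}
Let $\Sigma\in\St$, with outward unit conormal $\nu$. The first variation formula reads
\begin{equation}\label{eq:first}
 \int_\Sigma \mathrm{div}_\Sigma X=\int_\Gamma X\cdot\nu .
\end{equation}
Taking $X=x-p$ with $p\in\Gamma$ bounds the area of $\Sigma$ in terms of $\Gamma$. Since
$|(x-p)\cdot\nu(x)|\leq C|x-p|^2$ for $x,p\in\Gamma$, the usual derivation of the
monotonicity formula shows that
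\begin{equation}\label{eq:mono}
 r\longmapsto\Theta(\Sigma,p,r)+Cr\quad\text{is nondecreasing for }p\in\Gamma,
\end{equation}
with $C=C(\Gamma)$. Together with interior monotonicity, these facts give
\begin{equation}\label{eq:area}
 \Theta(\Sigma,x,r)\leq\Lambda(\Gamma)\qquad\text{for all }x\in\R^3,\ r>0.
\end{equation}

\begin{defn}
Consider a sequence $\Sigma_j$ such that either all $\Sigma_j\in\St$, or
$\Sigma_j=\mu_j(\Sigma_j'-p_j)$ with $\Sigma'_j\in\St$, $p_j\in\Gamma$ and
$1\leq\mu_j\to\infty$. We call it \emph{admissible} if the curves $\Gamma_j=\p\Sigma_j$
converge to a curve $\Gamma_\infty$ and $|\Sigma_j|$ converges to a varifold $V$.
\end{defn}

By \eqref{eq:area}, every such sequence has an admissible subsequence. The curve
$\Gamma_\infty$ is either $\Gamma$ or a line $L$ through the origin. Properties
\eqref{eq:mono} and \eqref{eq:area} hold for $\Sigma_j$ and $V$ with the same constants.
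In particular, $V$ has no mass on $\Gamma_\infty$.

By \eqref{eq:schoen}, \eqref{eq:area} and the maximum principle, the set
\[
 M=\spt V\setminus\Gamma_\infty
\]
is a properly embedded minimal surface in $\R^3\setminus\Gamma_\infty$ with
$|A|\leq C_0/\dist(\cdot,\Gamma_\infty)$. The varifold $V$ is $M$ with a locally constant
integer multiplicity $\theta$. Near $y\in M$, the surface $\Sigma_j$ consists of
$\theta(y)$ graphs that converge smoothly to $M$. Spheres carry no mass, so area ratios
are continuous in the radius and pass to the limit. From \eqref{eq:first},
\begin{equation}\label{eq:flux}
 |\delta V(X)|\leq\int_{\Gamma_\infty}|X|.
\end{equation}
Finally, a circle that links $\Gamma_\infty$ once also links $\Gamma_j$ once for large
$j$. If it is transverse to $M$, it therefore meets $M$ with odd total multiplicity. We
refer to this as \emph{parity}.

If $\Gamma_\infty=L$, the term $Cr$ in \eqref{eq:mono} disappears in the limit. Then
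$\Theta(V,p,\cdot)$ is nondecreasing for $p\in L$, and it is constant only if $V$ is a
cone with vertex $p$. By a diagonal argument, tangent cones of $V$ at points of
$\Gamma_\infty$ are again limits of admissible sequences. When $\Gamma_\infty=L$, the
same holds for tangent cones at infinity.

\begin{lem}[Conical limits]\label{lem:book}
Suppose that $\Gamma_\infty=L$ and that $V$ is a cone with vertex on $L$. Then
$V=\sum_{a=1}^{2m-1}|H_a|$ for some $m\geq1$ and some half-planes $H_a$ bounded by $L$.
If one half-plane $H$ occurs at least $m$ times, then $V$ equals
\[
 \F_m:=m|H|+(m-1)|{-H}|.
\]
\end{lem}

\begin{proof}
The link of $M$ is a properly embedded geodesic $1$-manifold in the unit sphere minus the
two points on $L$. Each component is a meridian joining these points or a great circle
avoiding them. By parity there is a meridian. Such a great circle would cross it, so
there are only meridians, and their total multiplicity is odd.

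Let $\nu_a$ be the outward conormal of $H_a$. By \eqref{eq:flux}, $|\sum\nu_a|\leq1$. If
$m$ of the $\nu_a$ equal $\nu$, then $\nu\cdot\sum\nu_a\geq m-(m-1)=1$. So equality
holds, and the remaining $m-1$ conormals equal $-\nu$.
\end{proof}

We call the cones in Lemma \ref{lem:book} \emph{books}, and the half-planes their
\emph{pages}. We write $\F_m$ regardless of the choice of $H$. The lemma shows that
densities at points of $\Gamma_\infty$, and at infinity when $\Gamma_\infty=L$, belong to
$\{\frac12,\frac32,\frac52,\dots\}$. The tangent cone at infinity of half of Enneper's
surface is $\F_2$, because $z^3$ opens a half-plane to the angle $3\pi$.

\subsection{Regular points and submerged points}

\begin{defn}
Given an admissible sequence, a point $q\in\Gamma_\infty$ is \emph{regular} if the
curvatures of the $\Sigma_j$ are uniformly bounded in some neighborhood of $q$. It is
\emph{submerged} if, in some neighborhood of $q$, the support of $V$ is a smooth embedded
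minimal surface without boundary that contains $\Gamma_\infty$.
\end{defn}

\begin{lem}[Propagation along the boundary]\label{lem:prop}
Suppose that each point of $\Gamma_\infty$ is regular or submerged. If one point is
submerged, then all are.
\end{lem}

\begin{proof}
The set of submerged points is open and $\Gamma_\infty$ is connected. So it suffices to
show that a regular point $q$ in the closure of this set is submerged.

Near $q$, a subsequence converges smoothly to a minimal half-disk $D$ bounded by
$\Gamma_\infty$, together with finitely many minimal disks. The disks through $q$ do not
cross one another, so they coincide by the maximum principle. We shrink the neighborhood
to exclude the others. Near a submerged point $q'$ close to $q$, the support of $V$ is a
surface without boundary. Hence there is a disk $P$ through $q$, and $D\subset P$ near
$q'$. Minimal surfaces are real analytic in the interior, so $D\subset P$ near $q$ as
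well. Thus $q$ is submerged.
\end{proof}

\begin{lem}[Embedded limits]\label{lem:emb}
Let $f:\Sigma\to\R^3$ be a proper minimal immersion of a connected surface that maps
$\p\Sigma$ bijectively onto $\Gamma_\infty$. Suppose that, on compact subsets, $f$ is a
smooth limit of embeddings. If $f(\inte\Sigma)\cap\Gamma_\infty=\emptyset$, then $f$ is
an embedding.
\end{lem}

\begin{proof}
Two interior sheets through one point cannot cross, so they coincide near that point.
Hence the proper map $f:\inte\Sigma\to\R^3\setminus\Gamma_\infty$ covers an embedded
connected surface. A point of $\Gamma_\infty$ has a single preimage, near which $f$ is
injective. By properness, nearby points of the image also have a single preimage. The
covering therefore has degree one.
\end{proof}

\begin{lem}[Entire limits]\label{lem:entire}
Consider an admissible sequence with $\Gamma_\infty=L$.
\begin{enumerate}
\item If all points of $L$ are regular, and $|A_{\Sigma_j}|(x_j)=1$ for a bounded sequence
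$x_j\in\Sigma_j$, then $V$ is half of Enneper's surface with multiplicity one.
\item If all points of $L$ are submerged, then the tangent cone of $V$ at infinity is
$\F_m$ for some $m\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i), the curvatures are locally uniformly bounded. A subsequence converges
smoothly to a proper, oriented, stable minimal immersion with quadratic area growth.
Exactly one component, $\Sigma_\infty$, has boundary. The others are planes by
\eqref{eq:schoen}, so $\Sigma_\infty$ is not flat.

Let $e$ be a unit vector along $L$. The function $\psi=N\cdot e$ on $\Sigma_\infty$ is
bounded, solves $J\psi=0$, and vanishes on the boundary. Let $\eta_R$ be the logarithmic
cutoff that equals $1$ on $B_R(0)$ and $0$ outside $B_{R^2}(0)$. Then
\[
 Q(\eta_R|\psi|)=Q(\eta_R\psi)=\int\psi^2|\nabla\eta_R|^2\leq C/\log R .
\]
Fix $\zeta\in C_c^\infty(\inte\Sigma_\infty)$. Since $Q\geq0$, the Cauchy--Schwarz
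inequality for the associated bilinear form gives, for large $R$,
\[
 Q(|\psi|,\zeta)^2=Q(\eta_R|\psi|,\zeta)^2\leq Q(\eta_R|\psi|)\,Q(\zeta)\longrightarrow0 .
\]
Thus $J|\psi|=0$ weakly. If $\psi\equiv0$, the Gauss map takes values in a circle and
$\Sigma_\infty$ is flat. So the strong maximum principle gives $\psi\neq0$ in the
interior.

An interior point of $\Sigma_\infty$ on $L$ would therefore be a transverse intersection.
It would persist as an intersection of $\inte\Sigma_j$ with $\Gamma_j$, which is
impossible. By Lemma \ref{lem:emb} and Theorem \ref{thm:perez}, $\Sigma_\infty$ is half
of Enneper's surface. Every plane crosses this surface, and the $\Sigma_j$ are embedded,
so there is no other component.

\medskip

In case (ii), $\spt V$ is a properly embedded minimal surface without boundary, and hence
is orientable. Let $P$ be the component containing $L$. By parity, the multiplicities on
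the two sides of $L$ differ. So $L$ divides $P$ into two surfaces. Each is stable, being
a smooth limit of stable surfaces away from $L$, and Theorem \ref{thm:perez} applies to
it. If one were half of Enneper's surface, analytic continuation would show that $P$
crosses itself. Thus $P$ is a plane.

The other components are planes by \eqref{eq:schoen}. They are disjoint from $P$, hence
parallel to it, and there are finitely many by \eqref{eq:area}. The tangent cone at
infinity is therefore $a|H|+b|{-H}|$ with $a,b\geq1$. Parity and \eqref{eq:flux} give
$|a-b|=1$.
\end{proof}

\section{A maximum principle for sheets and the curvature estimate}\label{sec:curv}

Here we show that sheets which collapse together at an infinitesimal scale remain
collapsed at a fixed scale. We then deduce Theorem \ref{thm:main}(i).

\subsection{Conformal distance between minimal surfaces}
For a positive function $w$ and a rectifiable arc $\gamma$, put
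\[
 \Le_w(\gamma)=\int_\gamma\frac{ds}{w}.
\]

\begin{lem}\label{lem:second}
Let $w$ be smooth and positive on an open subset of $\R^3$, with $\tr_P D^2w>0$ for every
$2$-plane $P$. Let $S$ and $S'$ be disjoint minimal surfaces without boundary. Then no
arc from $S$ to $S'$ in that set minimizes $\Le_w$ among nearby arcs from $S$ to $S'$.
\end{lem}

\begin{proof}
A minimizer $\gamma$ is a geodesic of $w^{-2}|dx|^2$ that meets $S$ and $S'$
orthogonally. Parametrize it by Euclidean arclength on $[0,l]$, so that
$\gamma''=-(\nabla w)^\perp/w$. Let $X$ be a unit normal field along $\gamma$ that is
parallel in the Euclidean normal bundle. Then
\[
 X'=-(X\cdot\gamma'')\gamma'=w^{-1}(\nabla w\cdot X)\,\gamma' .
\]
Choose a variation $\gamma_\tau=\gamma+\tau X+\frac12\tau^2Y+O(\tau^3)$ whose endpoints
move along geodesics of $S$ and $S'$. The terms containing $Y$ form the first variation
in the direction $Y$, which reduces to boundary terms. Since $X'$ is parallel to
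$\gamma'$, we get
\begin{align*}
 \frac{d^2}{d\tau^2}\Big|_{\tau=0}\Le_w(\gamma_\tau)
 &=\int_0^l\Big[D^2(w^{-1})(X,X)+2\big(\nabla(w^{-1})\cdot X\big)(X'\cdot\gamma')\Big]ds
   +\Big[\frac{Y\cdot\gamma'}{w}\Big]_0^l\\
 &=-\int_0^l\frac{D^2w(X,X)}{w^2}\,ds+\Big[\frac{Y\cdot\gamma'}{w}\Big]_0^l .
\end{align*}
At each endpoint, $Y$ is the vector-valued second fundamental form evaluated on $(X,X)$.
Now sum over two orthonormal choices of $X$. The boundary terms vanish by minimality, and
the sum of the two second variations is negative. This is a contradiction.
\end{proof}

\subsection{Crossings}
For the rest of the section we take
\begin{equation}\label{eq:w}
 w(x)=x_2-x_1^2+2x_2^2+2x_3^2,
\end{equation}
and write $B_r=B_r(0)$. The Hessian of $w$ has eigenvalues $-2,4,4$, so its trace on any
$2$-plane is at least $2$.

Two points $y,y'$ of an embedded surface $M$ are \emph{apart} if
$\dist_M(y,y')>2|y-y'|$; this includes points in different components. An
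\emph{$m$-crossing} is a rectifiable arc containing $m$ points of $M$ that are pairwise
apart. Both notions are invariant under similarities.

\begin{lem}[Maximum principle for crossings]\label{lem:cross}
There is $\e_0>0$, depending only on $C_0$, with the following property. Let
$K\subset\R^3$ be closed, with $0\in K$ and $w\leq0$ on $K\cap B_3$. Put
$d=\dist(\cdot,K)$, and let $M$ be a properly embedded minimal surface in
$\R^3\setminus K$ with $|A|\leq C_0/d$. Suppose that $m\geq2$ and that there is an
$m$-crossing $\gamma_0\subset B_1\cap\{w>0\}$ with $\ell:=\Le_w(\gamma_0)\leq\e_0$. Then
there is an $m$-crossing of Euclidean length at most $24\ell$ that meets
$\p B_1\cap\{w>0\}$.
\end{lem}

\begin{proof}
We first describe $M$ locally. For $x\in M$ and small $\eta=\eta(C_0)$, let $Z_x$ be the
solid cylinder centered at $x$, with axis normal to $M$, whose radius and half-height
equal $\eta d(x)$. By the curvature bound, disjoint pieces of $M$ at distance
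$O(\eta d(x))$ have tangent planes that differ by $O(\sqrt\eta)$. Hence each component of
$M\cap Z_x$ that meets $B_{\eta d(x)/2}(x)$ is a graph over the whole base disk, with
gradient at most $1/10$. We call these graphs the \emph{sheets at $x$}. They are ordered
by height, and only finitely many meet $\overline{U_x}$, where
\[
 U_x=B_{\eta d(x)/10}(x).
\]
Two points of $M\cap U_x$ are apart exactly when they lie on different sheets. Indeed, on
one sheet the intrinsic distance is at most $1.01$ times the Euclidean one. A path
joining different sheets must leave $Z_x$, so its length is at least $1.8\,\eta d(x)$.

\medskip

Choose $\delta>0$ so small that $v=w-\delta$ is positive on $\gamma_0$ and
$\Le_v(\gamma_0)\leq2\ell$. Let $\mathcal K$ be the class of $m$-crossings
$\gamma\subset\{v>0\}$ that meet $\overline{B_1}$ and satisfy $\Le_v(\gamma)\leq2\ell$.
We have $|\nabla w|\leq13$ on $B_3$. So on $B_{3/2}$ we have $v\leq13d-\delta$, and also
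$v\leq6$.

If $\e_0$ is small, each $\gamma\in\mathcal K$ stays in $B_{3/2}$. Since
$|\nabla\log v|\leq13/v$, the values of $v$ on $\gamma$ differ by a factor of at most
$e^{26\e_0}\leq2$. Thus, for every $x\in\gamma$ and for $\e_0$ small,
\begin{equation}\label{eq:length}
 \mathrm{length}(\gamma)\leq4\ell\,v(x)\leq\min\{24\ell,\ \eta d(x)/20\}.
\end{equation}

We claim that $\Le_v$ attains its minimum on $\mathcal K$. Take a minimizing sequence
$\gamma_i$ and points $x_i\in\gamma_i\cap M$. Since $d(x_i)\geq\delta/13$, we may assume
that $x_i\to x\in M$. By \eqref{eq:length}, for large $i$ the arc $\gamma_i$ lies in a
fixed compact subset of $U_x$. It meets $m$ different sheets at $x$, so its length is
bounded below independently of $i$. By \eqref{eq:length} again, $v$ is bounded away from
zero on the $\gamma_i$. The Arzel\`a--Ascoli theorem and lower semicontinuity now give a
minimizer $\gamma\in\mathcal K$ with $\gamma\subset U_x$.

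Suppose that $\gamma\subset B_1$. Let $S$ and $S'$ be the lowest and highest sheets that
it meets. Every arc in $U_x$ from $S$ to $S'$ meets all the sheets between them, and so
is an $m$-crossing. Hence a subarc of $\gamma$ from $S$ to $S'$ minimizes $\Le_v$ among
nearby arcs from $S$ to $S'$. This contradicts Lemma \ref{lem:second}. Therefore $\gamma$
meets $\p B_1$, and \eqref{eq:length} bounds its length.
\end{proof}

\subsection{Persistence of multiplicity}

\begin{prop}\label{prop:persist}
Let $\Gamma_j\to\Gamma_\infty$ be the boundaries of an admissible sequence, or let
$\Gamma_j=\Gamma_\infty$ for all $j$. Let $M_j$ be properly embedded minimal surfaces in
$\R^3\setminus\Gamma_j$ with $|A|\leq C_0/\dist(\cdot,\Gamma_j)$, converging smoothly
away from $\Gamma_\infty$ to a surface $M$ with multiplicity $\theta$. Let
$q_j\in\Gamma_j$ tend to $q$, and let $L$ be the line through $0$ parallel to the tangent
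of $\Gamma_\infty$ at $q$.

Suppose that, for some $t_j\to0$, the surfaces $(M_j-q_j)/t_j$ converge smoothly away
from $L$ to a union of half-planes bounded by $L$, one of which has multiplicity
$m\geq2$. Then for every sufficiently small $r>0$ there is a point
\[
 y\in M\cap\p B_r(q)\qquad\text{with}\qquad\dist(y,q+L)\geq r/3,\qquad\theta(y)\geq m .
\]
\end{prop}

\begin{proof}
Translate $q_j$ to the origin and dilate by $1/r$. Then apply a convergent sequence of
rotations, so that $\Gamma_j$ is tangent to the $x_1$-axis at $0$ and the half-plane of
multiplicity $m$ becomes $\{x_3=0,\ x_2\geq0\}$. Write $\varrho=(x_2^2+x_3^2)^{1/2}$. If
$r$ is small, independently of $j$, then $\varrho\leq x_1^2/10$ on $\Gamma_j\cap B_3$. On
that set,
\[
 w\leq x_1^2/10+2x_1^4/100-x_1^2\leq0 .
\]
So Lemma \ref{lem:cross} applies with $K=\Gamma_j$.

By hypothesis, a vertical segment through $(0,t_j/r,0)$ of length $o(t_j/r)$ is an
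$m$-crossing of $M_j$. On it, $w\geq t_j/r$, so its $\Le_w$-length tends to $0$. We
obtain $m$-crossings that meet $\p B_1\cap\{w>0\}$ and whose Euclidean lengths tend to
$0$. A subsequence converges to a point $y\in\p B_1$ with $w(y)\geq0$.

On $\p B_1$ we have $w\leq3\varrho^2+\varrho-1$, so $\varrho(y)\geq1/3$. In particular
$y\notin\Gamma_\infty$, and hence $y\in M$. Near $y$, the surface $M_j$ consists of
$\theta(y)$ graphs with small gradient. Points on the same graph are not apart. Thus
$\theta(y)\geq m$.
\end{proof}

\subsection{The curvature estimate}

\begin{prop}\label{prop:alt}
For every admissible sequence, each point of $\Gamma_\infty$ is regular or submerged.
\end{prop}

\begin{proof}
Suppose not. Among all admissible sequences and all points $q$ that are neither regular
nor submerged, choose a pair for which $\Theta(V,q)=m-\frac12$ is least. We pass to
subsequences freely.

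\medskip
\noindent
{\it Step 1: the scale of the curvature.} Since $q$ is not regular, there are $r_j\to0$
with $r_j\sup_{B_{r_j}(q)}|A_{\Sigma_j}|\to\infty$. Let $x_j$ maximize
$(2r_j-|x-q|)\,|A_{\Sigma_j}|(x)$ on $\Sigma_j\cap\overline{B_{2r_j}(q)}$, and put
$s_j=1/|A_{\Sigma_j}|(x_j)$. Then $s_j\to0$, and $|A_{\Sigma_j}|\leq2/s_j$ on balls about
$x_j$ of radius $R_js_j$, where $R_j\to\infty$. By \eqref{eq:schoen}, there is
$q_j\in\Gamma_j$ with $|x_j-q_j|\leq C_0s_j$. Lemma \ref{lem:entire}(i) shows that
$(\Sigma_j-q_j)/s_j$ converges to half of Enneper's surface.

By \eqref{eq:mono}, if $\rho_j\to0$ and $(\Sigma_j-q_j)/\rho_j$ converges to a varifold
$V'$, then
\begin{equation}\label{eq:upper}
 \Theta(V',0,R)\leq\Theta(V,q)=m-\tfrac12\qquad\text{for all }R>0.
\end{equation}
Taking $\rho_j=s_j$ and letting $R\to\infty$, we find that $m\geq2$.

\medskip
\noindent
{\it Step 2: there are $t_j\to0$ such that $(\Sigma_j-q_j)/t_j\to\F_m$.} If $m=2$, this
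follows from Step 1 by a diagonal argument.

Let $m\geq3$. The ratio $\Theta(\Sigma_j,q_j,r)$ is at most $\frac32+o(1)$ at $r=Rs_j$,
for each fixed $R$. It is at least $m-\frac12-Cr-o(1)$ at each fixed $r$. By continuity
and \eqref{eq:mono}, there are $\rho_j$ with
\[
 \Theta(\Sigma_j,q_j,\rho_j)=m-\tfrac34,\qquad\rho_j\to0,\qquad\rho_j/s_j\to\infty .
\]
Let $V'$ be the limit of the admissible sequence $(\Sigma_j-q_j)/\rho_j$, and let $L$ be
its boundary line. Then $\Theta(V',0,1)=m-\frac34$, so $V'$ is not a book. By
\eqref{eq:upper} and Lemma \ref{lem:book}, its density at infinity is $m-\frac12$. If
some $p\in L$ had density $m-\frac12$, then $V'$ would be a cone with vertex $p$, and
hence a book. So every point of $L$ has smaller density.

By the choice of $m$, every point of $L$ is regular or submerged for this new sequence.
The origin is not regular, because $\rho_j/s_j\to\infty$. By Lemma \ref{lem:prop}, all
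points of $L$ are submerged. By Lemma \ref{lem:entire}(ii), the tangent cone of $V'$ at
infinity is $\F_m$. A diagonal argument gives the scales $t_j$.

\medskip
\noindent
{\it Step 3: the tangent cones at $q$.} Apply Proposition \ref{prop:persist} to
$M_j=\inte\Sigma_j$. It shows that every tangent cone of $V$ at $q$ has a page of
multiplicity at least $m$. By Lemma \ref{lem:book}, every such cone has the form $\F_m$.
Fix $r_i\to0$ along which the rescalings of $V$ at $q$ converge to
$m|H|+(m-1)|{-H}|$.

The unweighted surfaces $(M-q)/r_i$ converge smoothly away from the boundary line to $H$
and $-H$, with certain multiplicities. Apply Proposition \ref{prop:persist} again, now to
the constant sequence $M_j=M$, whose limit has multiplicity one. It shows that both
multiplicities equal $1$. So a single sheet of $M$ converges to $H$, and $\theta=m$ on it.
Likewise a single sheet converges to $-H$, and $\theta=m-1$ on it.

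\medskip
\noindent
{\it Step 4: the point $q$ is submerged.} The sets $M_+=\{\theta\geq m\}$ and
$M_-=\{\theta<m\}$ are unions of components of $M$. Hence the varifolds $|M_\pm|$ are
stationary in $\R^3\setminus\Gamma_\infty$. By Step 3 and \eqref{eq:area},
$\Theta(M_\pm,q,r_i)\to\frac12$. By Theorem \ref{thm:allard}, near $q$ each
$\overline{M_\pm}$ is a $C^{1,\alpha}$ half-disk bounded by $\Gamma_\infty$, and
\[
 V=m|M_+|+(m-1)|M_-| .
\]
Let $\nu_\pm$ be the outward conormals. From \eqref{eq:flux} we get
$|m\nu_++(m-1)\nu_-|\leq1$ along $\Gamma_\infty$. Since $m\geq2$, this forces
$\nu_-=-\nu_+$. So the two half-disks form a $C^1$ graph that solves the minimal surface
equation weakly, and this graph is smooth. Thus $q$ is submerged, contrary to its choice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
If the estimate fails, there is an admissible sequence $\Sigma_j\in\St$ with
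$\sup|A_{\Sigma_j}|\to\infty$. By \eqref{eq:schoen}, some point of $\Gamma$ is not
regular. Proposition \ref{prop:alt} and Lemma \ref{lem:prop} then show that every point
of $\Gamma$ is submerged.

Let $p_0$ be a point of $\Gamma$ farthest from the origin. By the convex hull property,
$\spt V$ lies in the closed ball of radius $|p_0|$ about the origin. A minimal surface in
that ball cannot have $p_0$ as an interior point. So $p_0$ is not submerged, a
contradiction.
\end{proof}

\section{The analytic Lyapunov--Schmidt reduction and stability}\label{sec:LS}

Let $\Mi$ be the space of minimal surfaces spanning $\Gamma$, with the topology of smooth
convergence up to reparametrization. Let $\overline\St$ be the closure of $\St$ in $\Mi$.

\begin{lem}\label{lem:cpt}
The set $\overline\St$ is compact, and all its members are stable.
\end{lem}

\begin{proof}
By Theorem \ref{thm:main}(i) and \eqref{eq:area}, each $\Sigma\in\St$ is covered by a
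bounded number of graphs of a fixed size, over disks in the interior and over half-disks
along $\Gamma$. Interior and boundary Schauder estimates bound all their derivatives. So
every sequence in $\St$ has a subsequence that converges in $\Mi$. The eigenvalue
$\lambda_1$ is continuous on $\Mi$.
\end{proof}

The signed volume
\[
 \Vol(f)=\frac13\int_\Sigma f\cdot N
\]
is also continuous on $\Mi$. It plays the role that the mass functional has in \cite{Le}.

\begin{prop}[Arc through a nonisolated stable surface]\label{prop:arc}
Let $f\in\Mi$ be stable and nonisolated in $\Mi$. Then there is a real analytic curve
$t\mapsto u_t\in C^{2,\alpha}(\Sigma)$, $|t|<a$, with
\[
 u_0=0,\qquad u_t=0\ \text{ on }\p\Sigma,\qquad\p_tu_t>0\ \text{ in }\inte\Sigma,
\]
such that $t\mapsto f_t=f+u_tN$ is a homeomorphism onto a neighborhood of $f$ in $\Mi$.
Along this curve, $\lambda_1=0$, the area is constant, and $\Vol$ is strictly increasing.
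\end{prop}

\begin{proof}
Let $X=\{u\in C^{2,\alpha}(\Sigma):u|_{\p\Sigma}=0\}$ and $Y=C^{0,\alpha}(\Sigma)$. All
members of $\Mi$ have the same boundary, so each one near $f$ is a normal graph $f+uN$
with $u\in X$ small. Let $G(u)\in Y$ be the mean curvature of $f+uN$, normalized so that
$G'(0)=J$. It is an algebraic expression in $u$, $\nabla u$ and $\nabla^2u$ with smooth
coefficients. Since $Y$ is a Banach algebra, $G$ is real analytic near $0$. By elliptic
regularity, its small zeros are smooth, and their convergence in $X$ implies smooth
convergence.

If $\lambda_1>0$, then $J:X\to Y$ is invertible and $f$ is isolated. Hence $\lambda_1=0$.
The kernel of $J$ is spanned by a function $\phi$ that is positive in $\inte\Sigma$, and
$\p_\nu\phi<0$ on $\p\Sigma$ by Hopf's lemma. Let $X_1\subset X$ and $Y_1\subset Y$ be the
subspaces $L^2$-orthogonal to $\phi$. Then $J:X_1\to Y_1$ is an isomorphism.

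We apply the analytic implicit function theorem \cite[Theorem 15.3]{De} to the
$Y_1$-component of the equation $G(t\phi+v)=0$. It gives analytic functions
$v(t)\in X_1$ and $h(t)\in\R$ such that
\[
 G(t\phi+v(t))=h(t)\phi,\qquad v(0)=v'(0)=0 .
\]
Moreover, the zeros of $G$ near $0$ are exactly the functions $u_t=t\phi+v(t)$ for which
$h(t)=0$. Since $f$ is not isolated, the zeros of $h$ accumulate at $0$. Thus $h\equiv0$,
and the surfaces $f_t$ fill a neighborhood of $f$ in $\Mi$.

The function $\p_tu_t$ vanishes on $\p\Sigma$ and tends to $\phi$ in $C^1$ as $t\to0$. So
it is positive in $\inte\Sigma$ once $a$ is small. If $N_t$ is the unit normal of $f_t$,
the same is true of the normal velocity
\[
 \phi_t=(\p_tu_t)\,N\cdot N_t .
\]
Because all the $f_t$ are minimal, $\phi_t$ solves the Jacobi equation of $f_t$ with zero
boundary values. A positive eigenfunction is a first eigenfunction, so
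$\lambda_1(f_t)=0$. Finally, with the integral taken in the metric induced by $f_t$,
\[
 \frac{d}{dt}\Area(f_t)=0,\qquad\frac{d}{dt}\Vol(f_t)=\int_\Sigma\phi_t>0 .
\]
In particular, $t$ is a continuous function of $f_t$.
\end{proof}

Embeddedness is an open condition, so an arc can leave $\St$ only at a point of
$\overline\St\setminus\St$. Positivity of the velocity determines what happens there.

\begin{lem}[End of an arc]\label{lem:end}
Let $f\in\overline\St\setminus\St$, and let $f_t$ be as in Proposition \ref{prop:arc}.
Then the interior of $f$ meets $\Gamma$. After $a$ is decreased, the set of $t$ for which
$f_t$ is embedded is either $(0,a)$ or $(-a,0)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:emb}, the set $T=\{x\in\inte\Sigma:f(x)\in\Gamma\}$ is nonempty. For
small $|t|$, all the $f_t$ are injective on a fixed collar of $\p\Sigma$. In particular,
$T$ is compact.

For $x\in T$, use the normal coordinates $(y,z)\mapsto f(y)+zN(y)$ with $y$ in a small
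disk about $x$. A short arc of $\Gamma$ through $f(x)$ has the form $s\mapsto(y(s),z(s))$,
with $y(0)=x$ and $z(0)=0$. If $f_t$ is embedded, then $z(s)-u_t(y(s))$ never vanishes.
Its sign is therefore that of $-u_t(x)$, which is the sign of $-t$. Consequently, for
every $x\in T$:
\begin{itemize}
\item if $f_{t_i}$ is embedded for some $t_i\downarrow0$, then $z\leq0$ on the arc;
\item if $f_{t_i}$ is embedded for some $t_i\uparrow0$, then $z\geq0$ on the arc.
\end{itemize}
At least one case occurs, since $f\in\overline\St$. If both did, then $z\equiv0$, so
$f(T)$ would be open and closed in $\Gamma$. The point of $\Gamma$ farthest from the
origin would then be an interior point of $f$, which is impossible.

Suppose that only the first case occurs; the other is symmetric. We claim that the
interior of $f_t$ misses $\Gamma$ for all small $t>0$. Otherwise $f_{t_i}(x_i)\in\Gamma$
for some $t_i\downarrow0$ and some $x_i$ outside the collar. A subsequence of the $x_i$
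converges to a point $x\in T$. The corresponding arc of $\Gamma$ then contains points with
$z=u_{t_i}(x_i)>0$, a contradiction.

By the claim and Lemma \ref{lem:emb}, the set of $t\in(0,a)$ for which $f_t$ is embedded
is closed in $(0,a)$. It is also open and nonempty, so it equals $(0,a)$.
\end{proof}

\section{Finiteness}\label{sec:finite}

We now assemble the local descriptions from Section \ref{sec:LS}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) was proved in Section \ref{sec:curv}. By Proposition \ref{prop:arc} and Lemma
\ref{lem:end}, each $f\in\overline\St$ is of one of three types.
\begin{itemize}
\item It is isolated in $\overline\St$, and so belongs to $\St$.
\item It has a neighborhood in $\overline\St$ that is an open analytic arc contained in
$\St$.
\item It is not embedded, and it has a neighborhood in $\overline\St$ that is a half-open
arc with endpoint $f$, all of whose other points are embedded.
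\end{itemize}
By Lemma \ref{lem:cpt}, finitely many such neighborhoods cover $\overline\St$. Hence
$\overline\St$ is the disjoint union of a finite subset of $\St$ and a compact
$1$-manifold whose boundary is $\overline\St\setminus\St$.

No component of this manifold is a circle. Indeed, $\Vol$ would attain a maximum on such
a component, whereas it is strictly monotone near each point by Proposition
\ref{prop:arc}. So the components are closed arcs, and removing their endpoints leaves
$\St$. By Proposition \ref{prop:arc}, $\lambda_1=0$ on each arc, and the area and genus
are constant there. This proves (ii).

The first assertion of (iii) follows from Lemmas \ref{lem:cpt} and \ref{lem:end}. If
$\Gamma$ has total curvature at most $4\pi$, then every minimal surface spanning $\Gamma$
is embedded up to the boundary, by Ekholm--White--Wienholtz \cite[Theorem 3.2]{EWW}. So
there are no endpoints, and therefore no arcs.
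\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
A strictly stable surface cannot lie on an arc, where $\lambda_1=0$. A strict local
minimizer of area is minimal and stable. It cannot lie on an arc either, since the area
is constant there. So both kinds of surfaces belong to the finite set in Theorem
\ref{thm:main}(ii).
\end{proof}

\begin{rem}
We close with the limits of the method.
\begin{enumerate}
\item The curvature estimate is a global fact. Rescaled halves of Enneper's surface
violate its local analogue. The proof uses that $\Gamma$ is connected and has a point
farthest from the origin. It is by contradiction and gives no explicit constant.
\item Past an endpoint, an arc of Theorem \ref{thm:main} continues as a family of stable
immersed surfaces. The results of Section \ref{sec:curv} require embeddedness and do not
control that family. This is why the volume argument excludes circles but not arcs.
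\item Orientability is used in Lemma \ref{lem:entire} and in the simplicity of the first
eigenvalue. We make no claim about nonorientable or nonembedded surfaces.
\end{enumerate}
\end{rem}

\end{document}
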